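\documentclass{amsart}

\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage[margin=1.4in]{geometry}
\usepackage{hyperref}

\def\R{\mathbb{R}}
\def\H{\mathbb{H}}
\def\Sph{\mathbb{S}}
\def\cN{\mathcal{N}}
\def\cO{\mathcal{O}}
\def\la{\langle}
\def\ra{\rangle}
\def\del{\partial}
\DeclareMathOperator{\Isom}{Isom}
\DeclareMathOperator{\cd}{cd}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Hess}{Hess}
\def\dS{\mathrm{dS}}
\def\AdS{\mathrm{AdS}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{theoremA}{Theorem A}
\newtheorem*{theoremB}{Theorem B}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\numberwithin{equation}{section}
\setlist[enumerate]{label=(\roman*)}

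\title[Finite volume and free fundamental group]{Finite volume
  manifolds with curvature at most $-1$ and free fundamental group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
  In every dimension $n \ge 2$, we construct a complete Riemannian
  manifold of finite volume and sectional curvature at most $-1$ whose
  fundamental group is free of infinite rank. More generally, the
  fundamental group of an open $n$-manifold with such a metric can
  have any cohomological dimension from $1$ to $n-1$. This answers a
  question of Belegradek.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

A complete Riemannian $n$-manifold $M$ with sectional curvature
$K \le -1$ is aspherical, so its homotopy type is determined by its
fundamental group. If $M$ is closed, then the cohomological dimension
$\cd \pi_1(M)$ equals $n$. If $M$ is \textit{open} (connected,
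noncompact and without boundary) but has finite volume, one might
expect $\pi_1(M)$ to be nearly as large. This is so when the curvature
is also bounded below. In that case the ends of $M$ are cusps with
closed, aspherical, $\pi_1$-injective cross-sections
\cite{Eberlein80}, and $\cd \pi_1(M) = n-1$.

Much less is known without a lower curvature bound. Belegradek
\cite[Question 20.16]{Belegradek16} asked which values $\cd \pi_1(M)$
takes when $M$ is an open complete $n$-manifold of finite volume with
$K \le -1$. He asked the same under the weaker assumptions that
$K < 0$, or that $M$ is nonpositively curved of rank one.

We answer this question by showing that there is no restriction beyond
the obvious ones. Write $F_\infty$ for the free group of countably
infinite rank. Our main results are the following.

\begin{theoremA}
  Let $n \ge 2$, let $\Gamma < \Isom(\H^n)$ be a torsion-free convex
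  cocompact group which is not cocompact, and let
  $A \subset \H^n/\Gamma$ be compact. There is an open $n$-manifold
  $M$ with a complete smooth Riemannian metric such that:
  \begin{enumerate}
  \item $K \le -1$.
  \item $M$ has finite volume.
  \item $\pi_1(M) \cong \Gamma * \Gamma * F_\infty$.
  \item Some neighborhood of $A$ is isometric, as a Riemannian
    manifold, to an open subset of $M$.
  \end{enumerate}
\end{theoremA}

\begin{theoremB}
  For integers $n \ge 2$ and $k$, the following are equivalent:
  \begin{enumerate}
  \item Some open complete $n$-manifold $M$ of finite volume with
    $K \le -1$ has $\cd \pi_1(M) = k$.
  \item Some open complete $n$-manifold $M$ of finite volume with
    $K \le 0$ has $\cd \pi_1(M) = k$.
  \item $1 \le k \le n-1$.
  \end{enumerate}
\end{theoremB}

The conditions ``$K<0$'' and ``rank one'' lie between (i) and (ii), so
Theorem B settles all three cases of the question.

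\subsection{Special case: $\Gamma$ is trivial}

The trivial group is allowed in Theorem A. Thus in every dimension
there is a complete manifold of finite volume with $K \le -1$ which is
homotopy equivalent to a graph.

This has a consequence for finitely generated groups. Bowen
\cite{Bowen15} proved that for even $n \ge 4$, the bottom of the
spectrum of a hyperbolic $n$-manifold with free fundamental group is
bounded below by a positive constant depending only on $n$.
Corollary~\ref{cor:spectrum} shows that in no dimension does such a
bound hold under the assumption $K \le -1$.

\subsection{Earlier work on finite volume manifolds}

Several constructions give finite volume metrics with $K \le -1$ and
unbounded curvature. Belegradek \cite{Belegradek12} found them on
hyperplane complements in complex hyperbolic manifolds. Nguyen Phan
\cite{NguyenPhan11} built examples with hyperbolic cusp
cross-sections, and examples with infinitely generated fundamental
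group. Following an idea of Hamenst\"adt, she also rescaled infinite
cyclic covers of closed negatively curved manifolds to make their
volume finite. We know of no earlier example with $K \le -1$ and
$\cd \pi_1(M) < n-1$.

The situation is different if one bounds the curvature from below
instead. If $-1 \le K < 0$ and the volume is finite, then $M$ is the
interior of a compact manifold by a theorem of Gromov
\cite{Gromov78}. Avramidi and Nguyen Phan \cite{ANP19} proved that the
preimage of the ends in the universal cover then has no reduced
homology in degrees $\ge \lfloor n/2 \rfloor$. By Poincar\'e duality
this forces $\cd \pi_1(M) \ge n/2$. Theorem B shows that this
inequality has no counterpart for $K \le -1$.

\subsection{Possible generalizations: finitely generated groups}

The fundamental groups in Theorem A are infinitely generated, and our
method needs this. In particular we do not decide whether the interior
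of a handlebody of \emph{finite} genus carries a complete finite
volume metric with $K \le -1$ in every dimension. See
\cite{NguyenPhan11} and \cite[Question 20.18]{Belegradek16} for
related questions.

\subsection{Tools used in the proof}

We obtain $M$ by doubling a manifold $Q/\Gamma$ along its
boundary. Here $Q$ is a higher-dimensional substitute for an ideal
polygon. It is contractible, its boundary consists of disjoint totally
geodesic copies of $\H^{n-1}$, and $Q/\Gamma$ has finite volume.

The metric on $Q$ comes from anti-de Sitter space, where a convex
spacelike hypersurface automatically has $K \le -1$ and a lightlike
hyperplane has no volume. We first build a convex polyhedral
hypersurface with one spacelike face and infinitely many lightlike
faces. We then tilt the lightlike faces slightly and round off the
corners. The tilted faces have very small volume, and each of them
reaches a totally geodesic boundary component at finite distance.

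Convex domains bounded by lightlike hyperplanes are a basic tool in
Lorentzian geometry, going back to Mess \cite{Mess07}. It is also
known that an entire convex spacelike surface in Minkowski space can
be intrinsically incomplete; see Bonsante-Seppi-Smillie
\cite{BSS19}. Our rounding procedure is a variant of the regularized
maximum in \cite[Chapter I, Section 5]{Demailly}. The only result we
need to quote from Lorentzian geometry is the Gauss equation.

\section{Convex hypersurfaces in anti-de Sitter space}
\label{sec:background}

In this section we fix notation and explain how a convex function
determines a metric with $K \le -1$.

\subsection{Cones and rays}

Let $\la \cdot, \cdot \ra$ be the Minkowski form on $\R^{n,1}$, let
$L$ be the open cone of future timelike vectors, and set
\[
  \H^n = \{x \in L : \la x,x \ra = -1\}, \qquad
  \dS = \{\nu \in \R^{n,1} : \la \nu,\nu \ra = 1\}.
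\]
Let $\Sph$ be the sphere of rays in $\R^{n,1}$. We identify cones in
$\R^{n,1} \setminus \{0\}$, and also the sets $\H^n$ and $\dS$, with
their images in $\Sph$. Words such as ``compact'' then refer to the
topology of $\Sph$. In this way $\H^n$ is identified with $L$, and
$\del \H^n$ is the set of future null rays. Each $\nu \in \dS$
determines a hyperplane $H_\nu = \H^n \cap \nu^\perp$, and we write
$L_\nu = L \cap \nu^\perp$.

The group $\Isom(\H^n)$ acts linearly on $\R^{n,1}$. A discrete
subgroup $\Gamma$ with domain of discontinuity
$\Omega \subset \del \H^n$ acts properly discontinuously on
$\H^n \cup \Omega$. It is \textit{convex cocompact} if this action is
cocompact.

\subsection{Graphs of convex functions}

Give $\R^{n,2} = \R^{n,1} \times \R$ the form
$\la (x,t),(x',t') \ra = \la x,x' \ra - tt'$. \textit{Anti-de Sitter
  space} is the quadric $\AdS = \{X \in \R^{n,2} : \la X,X \ra = -1\}$.
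It is a Lorentzian manifold of constant curvature $-1$.

Let $U \subset \Sph$ be open, and let $f$ be a smooth function on the
cone $U$ which is homogeneous of degree one. We write $\nabla f$ for
its gradient with respect to the Minkowski form. We call $f$
\textit{admissible} if $\Hess f \ge 0$ and both of the quantities
\[
  \rho^2 = f(x)^2 - \la x,x \ra, \qquad
  J^2 = 1 - \la \nabla f, \nabla f \ra
\]
are positive. In this case we take $\rho, J > 0$ and define
\[
  X = \rho^{-1}(x, f(x)), \qquad N = (\nabla f, 1).
\]
The map $X$ embeds $U \subset \Sph$ into $\AdS$. Let $g$ be the
pullback of the metric of $\AdS$.

\begin{proposition}\label{prop:graph}
  If $f$ is admissible, then the following hold.
  \begin{enumerate}
  \item $g$ is a Riemannian metric with $K \le -1$.
  \item For $Z \in \AdS$, the function $u = -\la X, Z \ra$ satisfies
    \[
      |du|_g^2 = u^2 - 1 + J^{-2}\la N, Z \ra^2.
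    \]
  \item For $\nu \in \dS$, in the coordinates
    $(z,s) \mapsto z + s\nu$ with $z \in H_\nu$ and $s \in \R$, the
    volume element of $g$ is $J\rho^{-n-1}\,dz\,ds$. Here $dz$ is
    hyperbolic volume on $H_\nu$.
  \end{enumerate}
\end{proposition}
\begin{proof}
  (i) The vector $N$ is orthogonal to the tangent space of the graph
  of $f$, and this tangent space contains $X$ by homogeneity. Also
  $\la N,N \ra = -J^2 < 0$. So $X$ and $N$ span a negative definite
  plane. Its orthogonal complement is the tangent space of $X(U)$,
  which is therefore positive definite. Up to sign, the second
  fundamental form of $X(U)$ is $\mathrm{II} = (\rho J)^{-1}\Hess f$,
  which is semidefinite. Since the normal is timelike, the Gauss
  equation \cite[Chapter 4]{ONeill83} gives
  \[
    K(v,w) = -1 - \big(\mathrm{II}(v,v)\mathrm{II}(w,w) -
    \mathrm{II}(v,w)^2\big) \le -1
  \]
  for orthonormal $v, w$.

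  (ii) Up to sign, the gradient of $u$ is the component $Z^\top$ of
  $Z$ tangent to $X(U)$. Decomposing $Z$ orthogonally gives
  $-1 = |Z^\top|^2 - u^2 - J^{-2}\la N,Z \ra^2$.

  (iii) We compute the volume element of the graph of $f$ in two
  ways. Its metric is $\la \cdot,\cdot \ra - df^2$, with volume
  element $J\,dx$. For $x = \lambda(z + s\nu)$ this equals
  $J\lambda^n\,d\lambda\,dz\,ds$. The graph is also the cone over
  $X(U)$, with metric $-d\rho^2 + \rho^2 g$. This has volume element
  $\rho(z+s\nu)^{n+1}\lambda^n\,d\lambda\,d\vol_g$.
\end{proof}

\section{Convex geometry: systems of caps}
\label{sec:caps}

We now construct the piecewise linear function whose graph is the
polyhedral hypersurface described in the introduction. In this section
and the next, $\Gamma$ and $A$ are as in Theorem A. We may assume that
$A$ is nonempty, and we write $\widetilde A$ for its preimage in
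$\H^n$. Note that $\Omega$ is nonempty.

\subsection{Caps}

For $\nu \in \dS$, define
\[
  W_\nu = L + [0,\infty)\nu, \qquad
  D_\nu = \big(\overline{L_\nu} + [0,\infty)\nu\big) \setminus \{0\},
  \qquad B_\nu = D_\nu \cap \del \H^n.
\]
We call $D_\nu$ the \textit{cap} of $\nu$. In $\Sph$ it is the compact
solid cone with apex $\nu$ and base $\overline{H_\nu}$. It meets
$\overline{\H^n}$ in the half-space $\{\la \cdot,\nu \ra \ge 0\}$, and
$B_\nu$ is a closed round ball. The set $W_\nu$ is open, it meets
$\del \H^n$ in the interior of $B_\nu$, and
\begin{equation}\label{eq:W}
  W_\nu = L \cup \big(L_\nu + [0,\infty)\nu\big).
\end{equation}
For $\mu, \nu \in \dS$, write $\mu \preceq \nu$ if $\mu \in
D_\nu$. Taking closures in \eqref{eq:W} shows that this is equivalent
to $\mu \in \overline L + (0,\infty)\nu$.

\begin{lemma}\label{lem:order}
  The relation $\preceq$ is a partial order. If $\mu \preceq \nu$,
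  then $W_\mu \subset W_\nu$ and $B_\mu \subset B_\nu$. Two elements
  $\mu,\nu$ are comparable if and only if $\la \mu,\nu \ra \ge 1$.
\end{lemma}
\begin{proof}
  Transitivity and the two inclusions follow from the second
  description of $\preceq$. Antisymmetry holds because $B_\nu$
  determines $\nu$.

  Write $\mu = z + s\nu$ with $s = \la \mu,\nu \ra$, so that
  $\la z,z \ra = 1 - s^2$. If $\mu \preceq \nu$, then $s \ge 0$ and
  $\la z,z \ra \le 0$, so $s \ge 1$. Conversely, if $s \ge 1$, then
  $z$ or $-z$ lies in $\overline L$. In the first case
  $\mu \preceq \nu$, and in the second $\nu = (\mu - z)/s \preceq \mu$.
\end{proof}

All of our constructions take place in the set
\[
  \cO = \H^n \cup \Omega \cup \{\nu \in \dS : B_\nu \subset \Omega\}.
\]
When $\nu$ tends to $\xi \in \del \H^n$, the ball $B_\nu$ shrinks to
$\xi$. It follows that $\cO$ is open in $\Sph$. It also follows that
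for compact $E \subset \cO$, the union of $E \cap \overline{\H^n}$
with the balls $B_\nu$, $\nu \in E \cap \dS$, is a compact subset of
$\H^n \cup \Omega$. Hence $\Gamma$ acts properly discontinuously on
$\cO$, and it acts freely because it is torsion-free.

If $\nu \in \dS \cap \cO$, then $D_\nu \subset \cO$ by
Lemma~\ref{lem:order}. So finitely many $\Gamma$-orbits of such caps
form a locally finite family in $\cO$. In particular, every element of
such a family lies below a maximal one.

\subsection{Systems and their faces}

\begin{definition}
  A \textit{system} is a $\Gamma$-invariant set
  $\cN \subset \dS \cap \cO$ of pairwise incomparable elements, such
  that the interiors of the balls $B_\nu$, $\nu \in \cN$, cover
  $\Omega$. We call a system \textit{finite} if it consists of
  finitely many $\Gamma$-orbits. To a system we associate
  \[
    U = \bigcup_{\nu \in \cN} W_\nu, \qquad
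    T(x) = \max\Big(0,\ \sup_{\nu \in \cN} \la x,\nu \ra\Big).
  \]
  The \textit{faces} of the system are the sets
  \[
    C = \{x \in U : T(x) = 0\}, \qquad
    F_\nu = \{x \in U : T(x) = \la x,\nu \ra\} \quad (\nu \in \cN).
  \]
\end{definition}

The open set $U$ satisfies $\H^n \cup \Omega \subset U \subset \cO$
and $U + L \subset U$, and it contains no element of $\cN$. By
\eqref{eq:W} we have $T(x)^2 > \la x,x \ra$ on $U$. In particular
$C \subset \H^n$. Wherever $T$ is finite, each point of $U$ has a
unique \textit{normalized} representative $x$, satisfying
$T(x)^2 - \la x,x \ra = 1$.

\begin{lemma}\label{lem:incap}
  Let $x \in U$ and $y \in \dS \setminus U$, and put
  $s = \la x,y \ra$. If $s \ge 0$ and $s^2 > \la x,x \ra$, then
  $x - sy \in L_y$, and so $x \in D_y$. This applies in particular if
  $s \ge T(x)$.
\end{lemma}
\begin{proof}
  The vector $z = x - sy$ is timelike and orthogonal to $y$. If it
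  were past directed, then $sy = x - z$ would lie in
  $U + L \subset U$. But $U$ contains neither $0$ nor $y$.
\end{proof}

We apply this with $y = \nu \in \cN$. Since $\la \mu,\nu \ra < 1$ for
all other $\mu \in \cN$, we obtain
\begin{equation}\label{eq:face}
  \begin{gathered}
    F_\nu = \{z + s\nu : z \in H_\nu,\ s \ge h_\nu(z)\},\\
    h_\nu(z) = \max\Big(0,\ \sup_{\mu \in \cN \setminus \{\nu\}}
    \frac{\la z,\mu \ra}{1 - \la \mu,\nu \ra}\Big).
  \end{gathered}
\end{equation}
Here $z + s\nu$ is normalized and $T(z + s\nu) = s$. A point with
$s > h_\nu(z)$ belongs to no other face.

\begin{lemma}\label{lem:finite}
  For a finite system, the following hold.
  \begin{enumerate}
  \item $T$ is finite and continuous on $U$, and the faces form a
    locally finite closed cover of $U$.
  \item There is $c \ge 1$ such that every $\log(1 + h_\nu)$ is a
    $c$-Lipschitz function on $H_\nu$.
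  \item $C/\Gamma$ is compact, and every $h_\nu$ is proper.
  \item There is a continuous function $h$ on $U$ with $h = 0$ on $C$
    and $h(z + s\nu) = h_\nu(z)$ on $F_\nu$.
  \end{enumerate}
\end{lemma}
\begin{proof}
  (i) By Lemma~\ref{lem:incap} and the inequality
  $T(x)^2 > \la x,x \ra$, only those $\nu$ with $x \in D_\nu$
  contribute to $T(x)$. The caps are locally finite, and
  $F_\nu \subset D_\nu$.

  (ii) Suppose that $s = \la z,\mu \ra/(1 - \la \mu,\nu \ra)$ is
  nonnegative. Then $x = z + s\nu$ satisfies $\la x,\mu \ra = s$, so
  $x \in D_\mu \cap D_\nu$ by Lemma~\ref{lem:incap}. Only finitely
  many caps meet $D_\nu$. Hence $h_\nu$ is the maximum of $0$ and
  finitely many functions $\ell(z) = \la z,w \ra$ with
  $w \in \nu^\perp$. Each of these satisfies
  $|d\ell|^2 = \ell^2 + \la w,w \ra$ on $H_\nu$, so $\log(1+h_\nu)$ is
  Lipschitz. There are finitely many $\nu$ up to the action of
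  $\Gamma$.

  (iii) The set $C$ is closed in $\H^n \cup \Omega$, on which $\Gamma$
  acts cocompactly. Any ideal point $\xi$ of $H_\nu$ lies in $\Omega$,
  hence in the interior of some $B_\mu$ with $\mu \ne \nu$. Then
  $\la z,\mu \ra \to \infty$ as $z \to \xi$.

  (iv) At a normalized point $x$ lying in two faces, both formulas
  give $T(x)$.
\end{proof}

\begin{example}
  The map $x \mapsto (x,T(x))$ sends normalized points into $\AdS$. It
  induces the hyperbolic metric on $C$. On $F_\nu$ it induces the
  degenerate metric pulled back from $H_\nu$, because
  \begin{equation}\label{eq:null}
    \big\la (z + s\nu, s),\ (z' + s'\nu, s') \big\ra = \la z,z' \ra.
  \end{equation}
  Suppose that $n = 2$, that $\Gamma$ is trivial, and that the $H_\nu$
  are the lines containing the sides of a compact convex polygon
  $C$. Collapsing the degenerate directions leaves $C$ with a ray
  attached at each vertex. Along this ray, the two lines through the
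  vertex are glued to each other. The new caps added in the next lemma
  make these rays fork, far away from $C$.
\end{example}

\subsection{Adding caps}

The next lemma enlarges $U$ without disturbing the region where $h$ is
small.

\begin{lemma}\label{lem:add}
  Let $\cN$ be a finite system, let $R > 0$, and let
  $G_\nu \subset D_\nu \setminus \{\nu\}$, for $\nu \in \cN$, be an
  equivariant family of compact sets. There is a finite system
  $\cN' \supset \cN$, with associated open set $U'$, such that:
  \begin{enumerate}
  \item $G_\nu \subset U'$ for all $\nu \in \cN$.
  \item $\la x,\mu \ra < T(x)$ for all $\mu \in \cN' \setminus \cN$
    and all $x \in U$ with $h(x) \le R$.
  \end{enumerate}
\end{lemma}
\begin{proof}
  Let $Y$ be the union of $C$ and all points $z + h_\nu(z)\nu$ with
  $h_\nu(z) \le R$. By Lemma~\ref{lem:finite}, $Y$ is the
  $\Gamma$-orbit of a compact subset of $U$.

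  Consider a point $y \in G_\nu \setminus U$. It lies in neither
  $W_\nu$ nor $\Omega$. So we can write $y = \nu + \zeta \in \dS$,
  where $\zeta$ is a nonzero future null vector orthogonal to
  $\nu$. We claim that
  \begin{equation}\label{eq:strict}
    \la x,y \ra < T(x) \quad \text{for all } x \in U.
  \end{equation}
  If this fails at $x$, then $x = z + sy$ with $z \in L$ by
  Lemma~\ref{lem:incap}. Then $\la x,\zeta \ra = \la z,\zeta \ra < 0$,
  so $\la x,y \ra < \la x,\nu \ra \le T(x)$, a contradiction.

  The cap $D_y$ contains no $\kappa \in \cN$, since
  $\kappa \preceq y \preceq \nu$ would force $\kappa = y = \nu$. So
  $D_y$ has a compact neighborhood $E \subset \cO$ disjoint from
  $\cN$. Fix $o \in \H^n$, and let $\mu \in \dS$ be a positive
  multiple of $y - \epsilon o$, where $\epsilon > 0$. Then
  $y \in W_\mu$. Since $y \notin U$, it follows that $\mu \notin U$,
  and that $\mu$ does not lie below any element of $\cN$.

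  For small $\epsilon$ we have $D_\mu \subset E$, so no element of
  $\cN$ lies below $\mu$ either. By \eqref{eq:strict}, for small
  $\epsilon$ we also have $\la x,\mu \ra < T(x)$ on the compact set
  $Y \cap E$. The same inequality holds on $Y \setminus E$ by
  Lemma~\ref{lem:incap}. Any other point of $\{h \le R\}$ has the form
  $x + a\kappa$, with $\kappa \in \cN$, $x \in Y \cap F_\kappa$ and
  $a > 0$. Since $\la \kappa,\mu \ra < 1$, we get
  \[
    \la x + a\kappa, \mu \ra < T(x) + a = T(x + a\kappa).
  \]
  Thus $\mu$ and its translates satisfy the inequality in (ii).

  The sets $G_\nu \setminus U$ are compact, so they are covered by the
  sets $W_\mu$ for finitely many orbits of such $\mu$. We add the
  maximal elements of this family to $\cN$.
\end{proof}

\subsection{The limiting system}

Iterating Lemma~\ref{lem:add} gives the main result of this
section. Property (ii) below will be responsible for finite volume,
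and property (iv) for completeness.

\begin{proposition}\label{prop:system}
  There is a countable system $\cN$, consisting of infinitely many
  $\Gamma$-orbits, with the following properties.
  \begin{enumerate}
  \item $T$ and all the $h_\nu$ are finite and continuous, and the
    faces form a locally finite closed cover of $U$.
  \item $D_\nu \setminus \{\nu\} \subset U$ for every $\nu \in \cN$.
  \item $C/\Gamma$ is compact, and $\widetilde A$ meets no face
    $F_\nu$.
  \item There is a $\Gamma$-invariant function
    $\varphi : U \to [0,\infty)$ which vanishes on $C$ and satisfies
    $\varphi(z + s\nu) = \varphi_\nu(z)$ on $F_\nu$, where
    $\varphi_\nu$ is proper and $1$-Lipschitz on $H_\nu$. Each
    sublevel set of $\varphi$ meets only finitely many orbits of
    faces.
  \end{enumerate}
\end{proposition}
\begin{proof}
  Every point of $\Omega$ is interior to some ball
  $B_\nu \subset \Omega$ whose cap misses $\widetilde A$. We cover
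  $\Omega$ by the interiors of finitely many orbits of such balls, and
  keep the maximal ones. This gives a finite system $\cN_1$.

  We will construct finite systems
  $\cN_1 \subset \cN_2 \subset \cdots$ and numbers
  $0 = R_0 < R_1 < \cdots$. Write $U^k, T^k, h^k, h^k_\nu$ for the
  objects associated to $\cN_k$, and $c_k$ for the constant in
  Lemma~\ref{lem:finite}. Put $\cN_0 = \varnothing$, and say that the
  elements of $\cN_k \setminus \cN_{k-1}$ have \textit{generation}
  $k$. Whenever a new orbit appears, we choose points
  $o_\nu \in H_\nu$ equivariantly, and put
  \[
    b_\nu(x) = -\la x, o_\nu \ra, \qquad
    G_\nu^k = \{x \in D_\nu : \la x,\nu \ra \le k\,b_\nu(x)\}.
  \]
  The function $b_\nu$ is positive on $D_\nu \setminus \{\nu\}$, and
  the compact sets $G^k_\nu$ exhaust $D_\nu \setminus \{\nu\}$.

  Suppose that $\cN_k$ is given, with $G_\nu^{k-1} \subset U^k$ for
  $\nu \in \cN_{k-1}$. Choose $R_k$ so large that
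  \begin{enumerate}[label=(\alph*)]
  \item $\log(1 + R_k) \ge \log(1 + R_{k-1}) + c_k$;
  \item $h^k_\nu \le R_k$ on the ball of radius $k$ about $o_\nu$ in
    $H_\nu$, for all $\nu \in \cN_k$;
  \item $h^k \le R_k$ on $G^{k-1}_\nu$, for all $\nu \in \cN_{k-1}$.
  \end{enumerate}
  Then let $\cN_{k+1}$ be given by Lemma~\ref{lem:add}, applied to
  $R_k$ and the sets $G_\nu^k$.

  The union $\cN = \bigcup \cN_k$ is a system satisfying (ii). It is
  not finite. Indeed, in a finite system each $\nu$ has a neighborhood
  missing $\H^n$ and all other caps, and this neighborhood contains
  points of $D_\nu \setminus \{\nu\}$ outside $W_\nu$.

  By Lemma~\ref{lem:add}(ii) and induction, on the set
  $\{h^k \le R_k\}$ we have $T = T^k$ and $h^j = h^k$ for all
  $j \ge k$. Moreover this set meets no face of generation greater
  than $k$. In particular $C$ never changes, which gives (iii). By
  (c), these sets exhaust $U$, and therefore so do the open sets
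  $\{h^k < R_k\}$. Also $h_\nu = h^k_\nu$ where $h^k_\nu \le R_k$, and
  $h_\nu \ge h^k_\nu$ everywhere. That is,
  \begin{equation}\label{eq:stable}
    \min(h_\nu, R_k) = \min(h^k_\nu, R_k)
    \quad \text{for } \nu \in \cN_k.
  \end{equation}
  Together with (b) and Lemma~\ref{lem:finite}, this proves (i), and
  shows that each $h_\nu$ is proper.

  It remains to prove (iv). Let $\Phi : [0,\infty) \to [0,\infty)$ be
  the continuous function with $\Phi(0) = 0$ and
  $\Phi'(t) = c_j^{-1}(1+t)^{-1}$ on $(R_{j-1},R_j)$. By (a), it is
  unbounded. For $\nu$ of generation $k$, set
  \[
    \varphi_\nu = \Phi\big(\max(h_\nu, R_{k-1})\big).
  \]
  This function is proper and bounded below by $\Phi(R_{k-1})$. By
  \eqref{eq:stable} it is locally Lipschitz, and for $j \ge k$ it
  differs from $c_j^{-1}\log(1 + h^j_\nu)$ by a constant on the set
  $\{R_{j-1} < h_\nu < R_j\}$. Its derivative vanishes almost
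  everywhere outside these sets, so it is $1$-Lipschitz.

  Finally we check that the formulas for $\varphi$ agree on
  overlaps. Only faces of generation $1$ meet $C$, and $h_\nu = 0$ at
  such points. Let $x$ be a normalized point of $F_\nu \cap F_\mu$,
  where $\nu \ne \mu$ have generations $k \le l$. The two formulas
  give $\Phi(\max(T(x),R_{k-1}))$ and $\Phi(\max(T(x),R_{l-1}))$. If
  $k < l$, then $x \notin \{h^{l-1} \le R_{l-1}\}$, so
  $T(x) > R_{l-1}$. In either case the two values agree.
\end{proof}

\section{Theorem A}
\label{sec:theorem_a}

Fix the system $\cN$ given by Proposition~\ref{prop:system}, along
with the points $o_\nu$ and the functions $b_\nu$ from its proof. We
will approximate $T$ by an admissible function.

\subsection{The underlying manifold}

The open sets $\{z + s\nu : s > h_\nu(z)\}$ are pairwise disjoint. We
enlarge each of them by allowing the value $s = \infty$, with the
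topology of $H_\nu \times [0,\infty]$. This turns $U$ into a
topological manifold $Q$ with boundary
\[
  \del Q = \bigsqcup_{\nu \in \cN} H_\nu \times \{\infty\}.
\]
From now on $F_\nu$ includes its points with $s = \infty$. The
\textit{collar} of $\nu$ is the closed subset
$\{s \ge h_\nu(z) + 1\}$ of $F_\nu$.

The faces form a locally finite closed cover of $Q$. Since $\Gamma$
acts freely on $\cN$, and freely and properly discontinuously on $C$,
it acts freely and properly discontinuously on $Q$. The function
$\varphi$ extends continuously to $Q$, and it descends to a proper
function on $Q/\Gamma$. Finally, $U + L \subset U$ implies that $U$ is
star-shaped about any point of $\H^n$. Hence $Q$ is contractible.

\subsection{A locally finite cover}

Call $p \in U$ a \textit{base point} if $p \in C$, or if
$p = z + h_\nu(z)\nu$ for some $\nu$ and $z$. Each face has a
projection to $\H^n$: the inclusion for $C$, and $(z,s) \mapsto z$ for
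$F_\nu$. If $q$ lies in a common face with a base point $p$, let
$d_p(q)$ be the distance between their projections. By
\eqref{eq:null}, for normalized $p$ and $x$ in a common face we have
\begin{equation}\label{eq:cosh}
  \cosh d_p(x) = -\big\la (x,T(x)),\ (p,T(p)) \big\ra.
\end{equation}
So $d_p$ is well defined and continuous on the union of the faces
containing $p$. By Proposition~\ref{prop:system}(iv),
\begin{equation}\label{eq:lip}
  |\varphi(q) - \varphi(p)| \le d_p(q).
\end{equation}

\begin{lemma}\label{lem:cover}
  There is a $\Gamma$-invariant family of base points $p_\alpha$ and
  radii $r_\alpha \in (0,1/2]$ such that:
  \begin{enumerate}
  \item The sets $V_\alpha = \{d_{p_\alpha} \le 2r_\alpha\}$ are
    compact, and form a locally finite family in $Q$.
  \item Every face meeting $V_\alpha$ contains $p_\alpha$.
  \item The sets $\{d_{p_\alpha} < r\}$ are open in $Q$ for
    $r \le 2r_\alpha$, and the sets $\{d_{p_\alpha} < r_\alpha\}$
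    cover $Q$.
  \end{enumerate}
\end{lemma}
\begin{proof}
  For a base point $p$, the sets $\{d_p \le r\}$ are compact. As
  $r \to 0$ they decrease to $\{d_p = 0\}$. This set consists of $p$
  and one ray $\{z\} \times (h_\nu(z),\infty]$ in each face $F_\nu$
  containing $p$, so it meets only faces containing $p$. By local
  finiteness the same is true of $\{d_p \le 2r_p\}$ for some
  $r_p \in (0,1/2]$. It follows that $\{d_p < r\}$ is open for
  $r \le 2r_p$.

  Every $q \in Q$ satisfies $d_p(q) = 0$ for some base point $p$. For
  each integer $m \ge 0$, we can therefore cover $\varphi^{-1}[m,m+1]$
  by finitely many orbits of sets $\{d_p < r_p\}$ with
  $\varphi(p) \in [m,m+1]$. The resulting family is locally finite by
  \eqref{eq:lip}.
\end{proof}

We also need a thin neighborhood of each face $F_\nu$. Where
$b_\nu > 0$, put
\[
  \sigma_\nu(x) = \la x,\nu \ra / b_\nu(x).
\]

\begin{lemma}\label{lem:nbhd}
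  There is an equivariant family of closed subsets $E_\nu$ of $U$,
  with $F_\nu \cap U$ contained in the interior of $E_\nu$, such that:
  \begin{enumerate}
  \item $E_\nu$ is disjoint from $\widetilde A$, from the collar of
    every $\mu \ne \nu$, and from every $V_\alpha$ with
    $p_\alpha \notin F_\nu$.
  \item $b_\nu > 0$ on $E_\nu$, and $\sigma_\nu$ is a proper map
    $E_\nu \to [-1,\infty)$.
  \end{enumerate}
\end{lemma}
\begin{proof}
  It suffices to treat one $\nu$ from each orbit. The union of the
  sets listed in (i) is closed and disjoint from $F_\nu$. For an
  integer $m \ge 0$, the set $F_\nu \cap \{m \le \sigma_\nu \le m+1\}$
  is a compact subset of $U$, by
  Proposition~\ref{prop:system}(ii). Thicken it to a compact
  neighborhood in $U$ which avoids the sets in (i), and on which
  $b_\nu > 0$ and $\sigma_\nu \ge m-1$. We can arrange that these
  neighborhoods converge to $\nu$ in $\Sph$ as $m \to \infty$. Since
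  $\nu \notin U$, their union $E_\nu$ is closed in $U$.
\end{proof}

By (i), each $V_\alpha$ meets only finitely many $E_\nu$.

\subsection{Smoothing}

\begin{definition}
  A \textit{profile} is a smooth convex function $\theta$ on
  $[-1,\infty)$ such that $0 < \theta \le -\theta'$, and such that the
  \textit{thickness}
  \[
    \omega(\sigma) = (2 + \sigma)^3\,|\theta'(\sigma)|^{1/2}
  \]
  is at most $1/2$. A family of profiles $(\theta_\nu)_{\nu \in \cN}$,
  constant on $\Gamma$-orbits, is \textit{$\epsilon$-thin on
    $V_\alpha$} if $\omega_\nu(\sigma_\nu(x)) \le \epsilon$ for all
  $\nu$ and all $x \in E_\nu \cap V_\alpha$.
\end{definition}

\begin{lemma}\label{lem:profiles}
  Given numbers $\epsilon_\alpha > 0$, constant on $\Gamma$-orbits,
  there is a family of profiles which is $\epsilon_\alpha$-thin on
  $V_\alpha$ for every $\alpha$.
\end{lemma}
\begin{proof}
  Fix $\nu$. For each $m$, the compact set
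  $E_\nu \cap \{\sigma_\nu \le m\}$ meets only finitely many
  $V_\alpha$. So it is enough to make $\omega_\nu$ smaller than a
  given positive continuous function. Take
  $\theta_\nu(\sigma) = \int_\sigma^\infty e^{-G(t)}\,dt$, where $G$
  is smooth, $G' \ge 1$, and $G$ exceeds a suitable continuous
  function.
\end{proof}

Given a family of profiles, define a positive function on the cone
$E_\nu$ by
\[
  \eta_\nu = b_\nu \cdot \theta_\nu(\sigma_\nu).
\]
It is homogeneous of degree one. It is locally convex, because
$(s,b) \mapsto b\,\theta_\nu(s/b)$ is convex for $b > 0$. Dropping
some subscripts, its gradient is
\begin{equation}\label{eq:grad}
  \nabla\eta_\nu = \theta'\,\nu - (\theta - \sigma\theta')\,o_\nu,
  \qquad |\theta - \sigma\theta'| \le 2(2+\sigma)|\theta'|.
\end{equation}
For $\tau \in [1,2]$, put $N_\nu^\tau = (\nu + \tau\nabla\eta_\nu, 1)$.
Then
\[
  -\la N_\nu^\tau, N_\nu^\tau \ra
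  = 1 - (1 + \tau\theta')^2 + \tau^2(\theta - \sigma\theta')^2.
\]
Since $0 < -\theta' \le 1/4$, this gives
\begin{equation}\label{eq:norm}
  |\theta'| \le -\la N_\nu^\tau, N_\nu^\tau \ra
  \le 20\,(2+\sigma)^2|\theta'|.
\end{equation}

Fix a smooth probability density $\chi$ supported in $[1,2]$, with
mean $\bar\tau$. For $x \in U$, let $I(x)$ be the finite set of $\nu$
with $x \in E_\nu$, and define
\begin{equation}\label{eq:f}
  f(x) = \int \max\Big(0,\ \max_{\nu \in I(x)}
  \big(\la x,\nu \ra + \tau_\nu \eta_\nu(x)\big)\Big)
  \prod_{\nu \in I(x)} \chi(\tau_\nu)\,d\tau_\nu,
\end{equation}
with $f(x) = 0$ if $I(x)$ is empty. This function is
$\Gamma$-invariant and homogeneous of degree one, and it vanishes near
$\widetilde A$. It satisfies
\begin{equation}\label{eq:close}
  0 \le f - T \le 2\max_{\nu \in I(x)} \eta_\nu,
\end{equation}
so that $\rho \ge 1$ at normalized points. On the collar of $\nu$ we
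simply have
\begin{equation}\label{eq:collar}
  f(x) = \la x,\nu \ra + \bar\tau\,\eta_\nu(x).
\end{equation}

The next proposition contains all the estimates we need.

\begin{proposition}\label{prop:estimates}
  Fix $\alpha$ and $\delta > 0$. Let $p = p_\alpha$ be normalized, and
  let $Z = (p,T(p)) \in \AdS$. There is $\epsilon > 0$ such that the
  following hold whenever the profiles are $\epsilon$-thin on
  $V_\alpha$.
  \begin{enumerate}
  \item $f$ is smooth and admissible near every point of
    $V_\alpha \cap U$.
  \item $|\la N,Z \ra| \le \delta J$ on $V_\alpha \cap U$.
  \item The function $u = -\la X,Z \ra$ satisfies
    $|u - \cosh d_p| \le \delta$ on $V_\alpha \cap U$.
  \item $\vol_g\big((V_\alpha \cap U) \setminus C\big) \le \delta$.
  \end{enumerate}
\end{proposition}
\begin{proof}
  We use normalized representatives throughout. Implied constants may
  depend on $\alpha$, but not on the profiles.

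  The set $V_\alpha$ is the union of a compact set $P \subset U$ and
  finitely many \textit{tails}. A tail is the part of a collar lying
  over a compact subset of $H_\nu$. On a tail of $\nu$, the function
  $b_\nu = -\la z,o_\nu \ra$ is bounded, and no other $E_\mu$ is
  present. Hence $b_\nu$ is bounded on $E_\nu \cap V_\alpha$. On this
  set, thinness and \eqref{eq:grad} give
  \begin{equation}\label{eq:small}
    (2 + \sigma_\nu)\,\eta_\nu = O(\epsilon), \qquad
    \nabla\eta_\nu = O\big(\epsilon\,|\theta_\nu'|^{1/2}\big).
  \end{equation}

  (i) The frontier of $E_\nu$ in $U$ misses $F_\nu$ and every
  collar. So it meets $V_\alpha$ in a compact subset of $P$, on which
  $\la x,\nu \ra < T(x)$. For small $\epsilon$ we then have
  $\la x,\nu \ra + 2\eta_\nu(x) < T(x)$ on this subset.

  Let $x_0 \in V_\alpha \cap U$, and let $I$ be the set of $\nu$ such
  that $x_0$ is interior to $E_\nu$. Near $x_0$, the function $T$ is
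  the maximum of $0$ and the $\la x,\nu \ra$ with $\nu \in I$. By the
  previous paragraph, no other index affects the maximum in
  \eqref{eq:f} near $x_0$. So there we can replace $I(x)$ by the fixed
  set $I$. This shows that $f$ is convex near $x_0$. It is also
  smooth, since
  \[
    f(x) = \int_0^\infty \Big(1 - \prod_{\nu \in I}
    \Xi\Big(\frac{t - \la x,\nu \ra}{\eta_\nu(x)}\Big)\Big)\,dt,
  \]
  where $\Xi$ is the distribution function of $\chi$.

  For fixed $x$ and almost every $(\tau_\nu)$, the maximum in
  \eqref{eq:f} is attained by just one term. Let $\lambda_\nu$ be the
  probability that this is the term indexed by $\nu$, and let
  $\lambda_0$ be the probability that it is the term $0$.
  Differentiating under the integral, we find
  \[
    N = \lambda_0 N_0 + \sum_{\nu \in I} \lambda_\nu N_\nu,
  \]
  where $N_0 = (0,1)$, and each $N_\nu$ equals $N_\nu^\tau$ for some
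  $\tau \in [1,2]$.

  We have $\la N_0,N_0 \ra = \la N_0,N_\nu \ra = -1$. For distinct
  $\mu,\nu \in I$ we have
  $\la N_\mu,N_\nu \ra = \la \mu,\nu \ra - 1 + O(\epsilon)$, which is
  negative for small $\epsilon$. So every term in the expansion of
  $J^2 = -\la N,N \ra$ is nonnegative. By \eqref{eq:norm},
  \begin{equation}\label{eq:J}
    J^2 \ge \lambda_0^2 + \sum_{\nu \in I}
    \lambda_\nu^2\,|\theta_\nu'| > 0.
  \end{equation}
  Thus $f$ is admissible near $x_0$.

  (ii) If $\lambda_0 > 0$ at $x_0$, then $x_0 \in C$. In that case
  $p \in C$ by Lemma~\ref{lem:cover}(ii), and so
  $\la N_0,Z \ra = -T(p) = 0$. If $\nu \in I$, then $p \in F_\nu$ by
  Lemma~\ref{lem:nbhd}(i), so $\la p,\nu \ra = T(p)$. Hence
  $\la N_\nu,Z \ra = \tau\la \nabla\eta_\nu, p \ra$. By
  \eqref{eq:small} and \eqref{eq:J}, each term
  $\lambda_\nu \la N_\nu,Z \ra$ is $O(\epsilon J)$.

  (iii) By \eqref{eq:cosh},
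  \[
    u = \frac{\cosh d_p + (f - T)\,T(p)}{\rho}, \qquad
    \rho^2 = 1 + 2T(f - T) + (f - T)^2.
  \]
  The function $T$ is bounded on $P$, and it equals $b_\nu\sigma_\nu$
  on a tail of $\nu$. So by \eqref{eq:close} and \eqref{eq:small},
  both $f - T$ and $T(f-T)$ are $O(\epsilon)$.

  (iv) By Proposition~\ref{prop:graph}(iii), the volume element on
  $F_\nu$ is at most $J\,dz\,ds$. On a tail, \eqref{eq:collar} and
  \eqref{eq:norm} give $J \le 5\epsilon(2 + \sigma_\nu)^{-2}$, and
  $ds = b_\nu\,d\sigma_\nu$ for fixed $z$. So the tails have volume
  $O(\epsilon)$.

  On $P$ we have $J = O(1)$. The points of $P$ lying in two faces form
  a compact set of measure zero. Choose an open neighborhood of this
  set whose contribution to the volume is at most $\delta/2$,
  independently of the profiles. On the remaining compact part of
  $P \cap F_\nu$, we have $\lambda_\nu = 1$ once $\epsilon$ is
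  small. There $J = O(\epsilon)$ by \eqref{eq:norm}.
\end{proof}

We can now fix the metric. Choose numbers $\delta_\alpha > 0$,
constant on $\Gamma$-orbits, whose sum over a set of orbit
representatives is finite. We also take them so small that
\begin{equation}\label{eq:delta}
  \int_{\cosh r_\alpha + \delta_\alpha}^{\cosh 2r_\alpha - \delta_\alpha}
  \frac{du}{\sqrt{u^2 - 1 + \delta_\alpha^2}} \ge \frac{r_\alpha}{2}.
\end{equation}
This is possible because the integral tends to $r_\alpha$ as
$\delta_\alpha \to 0$. Proposition~\ref{prop:estimates} provides
numbers $\epsilon_\alpha$, which we may take constant on orbits, and
Lemma~\ref{lem:profiles} then provides the profiles. The resulting
function $f$ is admissible on all of $U$. By
Proposition~\ref{prop:graph}, it determines a $\Gamma$-invariant
metric $g$ on $U$ with $K \le -1$. Near $\widetilde A$, this is the
hyperbolic metric.

\subsection{The metric near the boundary}

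\begin{lemma}\label{lem:boundary}
  The smooth structure and the metric $g$ extend $\Gamma$-invariantly
  from $U$ to $Q$. Each component of $\del Q$ has a neighborhood
  isometric to a neighborhood of the boundary hyperplane in a closed
  half-space of $\H^n$.
\end{lemma}
\begin{proof}
  We work in the interior of the collar of $\nu$, and drop the
  subscript. Write $z = bo + y$, where $y$ lies in the Euclidean space
  $\{o,\nu\}^\perp \subset \R^{n,1}$ and $b^2 = 1 + |y|^2$. By
  \eqref{eq:collar}, the point $x = z + s\nu$ satisfies
  \[
    (x,f(x)) = b\,\gamma(\sigma) + (y,0), \qquad
    \gamma(\sigma) = \big(o + \sigma\nu,\
    \sigma + \bar\tau\theta(\sigma)\big).
  \]
  Put $m^2 = -\la \gamma,\gamma \ra
  = 1 + 2\bar\tau\sigma\theta + \bar\tau^2\theta^2$ and
  $\hat\gamma = \gamma/m$. Then $m \ge 1$, and $m \to 1$ as
  $\sigma \to \infty$. We compute
  \[
    \la \hat\gamma', \hat\gamma' \ra
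    = \frac{1 - (1 + \bar\tau\theta')^2 + (m')^2}{m^2}.
  \]
  This is positive, and it is
  $O\big((2+\sigma)^2|\theta'|\big) = O\big((2+\sigma)^{-4}\big)$. So
  the length $\ell(\sigma)$ of $\hat\gamma|_{[\sigma,\infty)}$ is
  finite, and it decreases strictly to $0$.

  Now put $w = y/\rho$, where $\rho^2 = m^2 + (m^2 - 1)|y|^2$. Then
  $X = \sqrt{1 + |w|^2}\,\hat\gamma + (w,0)$, and therefore
  \[
    g = |dw|^2 - \Big(d\sqrt{1 + |w|^2}\Big)^2 + (1 + |w|^2)\,d\ell^2.
  \]
  This is the metric of $\H^n$ in the coordinates
  \[
    (w,\ell) \mapsto \Big(w,\ \sqrt{1+|w|^2}\,\sinh\ell,\
    \sqrt{1+|w|^2}\,\cosh\ell\Big),
  \]
  in which $\{\ell \ge 0\}$ is a half-space.

  The map $(y,\sigma) \mapsto (w,\ell)$ extends continuously by
  $(y,\infty) \mapsto (y,0)$. Its inverse is given by
  $y = mw\,(1 - (m^2-1)|w|^2)^{-1/2}$, so it is a homeomorphism onto a
  neighborhood of $\{\ell = 0\}$ in $\{\ell \ge 0\}$. We use these
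  maps as boundary charts for $Q$.
\end{proof}

\subsection{Completeness and finite volume}

\begin{proposition}\label{prop:complete}
  $Q/\Gamma$ has finite volume, and its closed metric balls are
  compact.
\end{proposition}
\begin{proof}
  The set $C/\Gamma$ is compact. By
  Proposition~\ref{prop:estimates}(iv), its complement has volume at
  most the sum of the $\delta_\alpha$ over orbit representatives. So
  the volume is finite.

  Since $\varphi$ is proper on $Q/\Gamma$, for the second assertion it
  is enough to prove
  \begin{equation}\label{eq:coarse}
    |\varphi(q) - \varphi(q')| \le 6\,d_g(q,q') + 2.
  \end{equation}
  By continuity we may assume that $q,q' \in U$, and consider only
  paths in $U$.

  Divide a piecewise smooth path from $q$ to $q'$ into steps as
  follows. At the start of a step, choose $\alpha$ such that the
  current point lies in $\{d_{p_\alpha} < r_\alpha\}$. The step ends
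  when the path first leaves the open set
  $\{d_{p_\alpha} < 2r_\alpha\}$, or when the path ends. During the
  step the path stays in $V_\alpha$, and $\varphi$ changes by at most
  $3r_\alpha \le 2$, by \eqref{eq:lip}.

  Consider a step which ends at a point with
  $d_{p_\alpha} = 2r_\alpha$. The function $u$ from
  Proposition~\ref{prop:estimates}(iii) starts below
  $\cosh r_\alpha + \delta_\alpha$, and ends at or above
  $\cosh 2r_\alpha - \delta_\alpha$. By
  Propositions~\ref{prop:graph}(ii) and~\ref{prop:estimates}(ii),
  \[
    |du|_g^2 \le u^2 - 1 + \delta_\alpha^2
  \]
  along the step. So by \eqref{eq:delta}, the step has length at least
  $r_\alpha/2$. Thus $\varphi$ changes by at most six times the length
  of the step.

  The path meets only finitely many $V_\alpha$, so there are finitely
  many steps. Summing over them gives \eqref{eq:coarse}.
\end{proof}

\begin{proof}[Proof of Theorem A]
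  Let $M$ be the double of $Q/\Gamma$ along its boundary. By
  Lemma~\ref{lem:boundary}, the doubled metric is smooth, and it is
  hyperbolic near the gluing locus. So $K \le -1$ everywhere. The
  folding map $M \to Q/\Gamma$ is proper and $1$-Lipschitz. Hence
  Proposition~\ref{prop:complete} shows that $M$ is complete and has
  finite volume. It contains a copy of a neighborhood of $A$, because
  $f$ vanishes near $\widetilde A$.

  Since $Q$ is contractible, $\pi_1(Q/\Gamma) \cong \Gamma$. The group
  $\Gamma$ acts freely on $\cN$ with infinitely many orbits, so the
  boundary of $Q/\Gamma$ is a countably infinite disjoint union of
  copies of $\H^{n-1}$. In particular $M$ is open. It is a graph of
  spaces with two vertex spaces $Q/\Gamma$, joined by countably
  infinitely many contractible edge spaces. Van Kampen's theorem gives
  $\pi_1(M) \cong \Gamma * \Gamma * F_\infty$.
\end{proof}

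\section{Theorem B}
\label{sec:theorem_b}

We finish by applying Theorem A to particular groups $\Gamma$.

\begin{proof}[Proof of Theorem B]
  Clearly (i) implies (ii). Suppose that $M$ is as in (ii). It is
  aspherical, and being open, it is homotopy equivalent to a complex
  of dimension at most $n-1$. So $k \le n-1$. A simply connected
  complete manifold with $K \le 0$ has infinite volume, so $\pi_1(M)$
  is nontrivial and $k \ge 1$.

  Now assume (iii). If $k = 1$, apply Theorem A to the trivial
  group. If $2 \le k \le n-1$, let $\Gamma$ be the fundamental group
  of a closed hyperbolic $k$-manifold; these exist in every dimension
  by \cite{Borel63}. Extend its action from $\R^{k,1}$ to $\R^{n,1}$
  by the identity on the orthogonal complement. Then $\Gamma$ is a
  torsion-free convex cocompact subgroup of $\Isom(\H^n)$ which is not
  cocompact. The manifold given by Theorem A satisfies
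  \[
    \cd \pi_1(M) = \cd(\Gamma * \Gamma * F_\infty)
    = \max(\cd\Gamma, 1) = k. \qedhere
  \]
\end{proof}

\begin{corollary}\label{cor:spectrum}
  For every $n \ge 2$ and $\epsilon > 0$, there is a complete
  $n$-manifold with $K \le -1$ and finitely generated free fundamental
  group, on which the bottom of the spectrum of the Laplacian is less
  than $\epsilon$.
\end{corollary}
\begin{proof}
  Let $M$ be given by Theorem A for the trivial group, and fix
  $q \in M$. The functions
  $\psi_R = \min(1, \max(0, R - d(q,\cdot)))$ have compact
  support. Since $M$ has finite volume, their Rayleigh quotients tend
  to $0$ as $R \to \infty$. Choose $R$ so that the quotient is less
  than $\epsilon$, and choose a compact connected codimension-zero
  submanifold $M_0$ containing the support of $\psi_R$ in its
  interior.

  The image of $\pi_1(M_0)$ in $\pi_1(M)$ is a finitely generated free
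  group. The submanifold $M_0$ lifts isometrically to the
  corresponding cover of $M$. Extending $\psi_R$ by zero gives a test
  function on this cover with the same Rayle igh quotient.
\end{proof}

\begin{thebibliography}{BSS19}

\bibitem[ANP19]{ANP19} G.~Avramidi and T.~T. Nguyen Phan, \emph{Half
    dimensional collapse of ends of manifolds of nonpositive
    curvature}, Geom. Funct. Anal. \textbf{29} (2019),
  arXiv:1608.02185.

\bibitem[Bel12]{Belegradek12} I.~Belegradek, \emph{Complex hyperbolic
    hyperplane complements}, Math. Ann. \textbf{353} (2012), 545--579.

\bibitem[Bel16]{Belegradek16} I.~Belegradek, \emph{Topology of open
    nonpositively curved manifolds}, in Geometry, topology, and
  dynamics in negative curvature, London Math. Soc. Lecture Note
  Ser. 425, Cambridge Univ. Press, 2016. Numbering as in
  arXiv:1306.1256.

\bibitem[BSS19]{BSS19} F.~Bonsante, A.~Seppi, and P.~Smillie,
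  \emph{Entire surfaces of constant curvature in Minkowski 3-space},
  Math. Ann. \textbf{374} (2019), 1261--1309.

\bibitem[Bor63]{Borel63} A.~Borel, \emph{Compact Clifford-Klein forms
    of symmetric spaces}, Topology \textbf{2} (1963), 111--122.

\bibitem[Bow15]{Bowen15} L.~Bowen, \emph{Cheeger constants and
    $L^2$-Betti numbers}, Duke Math. J. \textbf{164} (2015), 569--615.

\bibitem[Dem]{Demailly} J.-P. Demailly, \emph{Complex analytic and
    differential geometry}, open content book, Institut Fourier.

\bibitem[Ebe80]{Eberlein80} P.~Eberlein, \emph{Lattices in spaces of
    nonpositive curvature}, Ann. of Math. (2) \textbf{111} (1980),
  435--476.

\bibitem[Gro78]{Gromov78} M.~Gromov, \emph{Manifolds of negative
    curvature}, J. Differential Geom. \textbf{13} (1978), 223--230.

\bibitem[Mes07]{Mess07} G.~Mess, \emph{Lorentz spacetimes of constant
    curvature}, Geom. Dedicata \textbf{126} (2007), 3--45.

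\bibitem[NP11]{NguyenPhan11} T.~T. Nguyen Phan, \emph{On finite
    volume, negatively curved manifolds}, arXiv:1110.4087, 2011.

\bibitem[O'N83]{ONeill83} B.~O'Neill, \emph{Semi-Riemannian geometry
    with applications to relativity}, Academic Press, 1983.

\end{thebibliography}

\end{document}
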